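\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,enumitem}
\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}\newcommand{\cF}{\mathcal F}\newcommand{\cO}{\mathcal O}\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}\newcommand{\cV}{\mathcal V}
\newcommand{\fm}{\mathfrak m}\newcommand{\fa}{\mathfrak a}\newcommand{\ff}{\mathfrak f}
\newcommand{\one}{\mathbf 1}\newcommand{\bT}{\mathbb T}\newcommand{\bc}{\mathsf{bc}}\newcommand{\Nef}{\mathsf N}
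\DeclareMathOperator{\Perf}{Perf}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\NE}{NE}\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Cone}{Cone}

\begin{document}
\title[Mirror symmetry for arbitrary reflexive polytopes]{Homological mirror symmetry for Batyrev mirror pairs from arbitrary reflexive polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove homological mirror symmetry for the Calabi--Yau hypersurfaces that Batyrev associates to an arbitrary reflexive polytope, assuming only that the symplectic side is smooth and of complex dimension at least two. In particular, the theorem applies to every reflexive polytope of dimension three or four. It holds in every characteristic, and split-generation of the relative Fukaya category is proved directly.
\end{abstract}
\maketitle

\section{Introduction}

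To a pair of dual reflexive polytopes, Batyrev attached two families of Calabi--Yau hypersurfaces in toric varieties, and proposed that they are mirror \cite{Bat}. For such a pair, Kontsevich's homological mirror symmetry (HMS) conjecture predicts that the Fukaya category of one side is the derived category of the other. This was proved for the quartic surface in \cite{Sei}, for projective hypersurfaces in \cite{She15}, and for reflexive simplices in \cite{SS,GHHPS2}. Projective K3 surfaces are treated by a different method in \cite{HK}.

The closest earlier result is the theorem of Ganatra, Hanlon, Hicks, Pomerleano and Sheridan \cite[Theorem B]{GHHPS}. Its main hypothesis is that the toric Fano variety containing the mirror is smooth. This holds for $124$ of the $473{,}800{,}776$ four-dimensional reflexive polytopes \cite{KS}. That theorem also excludes finitely many characteristics. It gives an embedding, which becomes an equivalence under structural hypotheses on the Fukaya category; these hypotheses are the subject of \cite{She25} and its sequel. Since then, Shende \cite{Sh24} and Ko\v zevnikov \cite{Ko} have extended the results at large volume. Bai and Haney \cite{BH} have constructed a mirror functor for maximally unipotent degenerations under two geometric assumptions, and have used \cite{GHHPS} to identify their mirror with Batyrev's in the cases covered there. In this paper we remove the hypotheses on the mirror toric variety, on the characteristic, and on the Fukaya category.

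We describe the two sides in Sections \ref{ss:toric}--\ref{ss:B}, state the theorem in Section \ref{ss:statement}, and outline its proof in Section \ref{ss:overview}.

\subsection{Toric data}\label{ss:toric}
Let $M\cong\Z^n$ with $n\ge3$, and let $\Delta\subset M_\R$ be a reflexive polytope with vertex set $V$. Its dual is
\[\Delta^*=\{u\in M^*_\R:\langle u,\alpha\rangle\ge-1\text{ for all }\alpha\in V\}.\]
For a lattice point $u\in\partial\Delta^*$ put $V(u)=\{\alpha\in V:\langle u,\alpha\rangle=-1\}$. We call $u$ a \emph{root} if $|V(u)|=1$. The other boundary lattice points are those on faces of codimension at least two, and they form a set $P$. A vertex $p$ of $\Delta^*$ has $|V(p)|\ge n\ge 3$.

Given $\kappa\in\R_{>0}^P$, let $\psi_\kappa$ be the largest convex, positively homogeneous function on $M^*_\R$ with $\psi_\kappa(p)\le\kappa_p$. Let $\Sigma_\kappa$ be its fan of domains of linearity. We assume throughout the \emph{MPCS condition} of \cite{GHHPS}: $\Sigma_\kappa$ is a simplicial refinement of the face fan of $\Delta^*$ with set of ray generators $P$, and its cones over faces of codimension at least two are smooth.

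\subsection{Symplectic construction}
Let $f$ be a $\Delta$-regular Laurent polynomial on $M^*_{\C^*}$. This means that its Newton polytope is $\Delta$ and that its restriction to each face has smooth zero locus. The closure $X$ of $\{f=0\}$ in the toric variety $Y_\kappa$ of $\Sigma_\kappa$ is a smooth Calabi--Yau manifold of dimension $n-1$. The toric boundary cuts out a simple normal crossings divisor $D=\bigcup_{p\in P}D_p$. Each $D_p$ is smooth, but it may be disconnected. We give $X$ a K\"ahler form in the class $\sum\kappa_p[D_p]$.

Let $\Bbbk$ be a field and $K\subset\R$ a subgroup containing all $\kappa_p$. Let $\Lambda$ be the Novikov field of series $\sum c_jq^{k_j}$ with $c_j\in\Bbbk$, $k_j\in K$, $k_j\to\infty$, and let $\Lambda_{\ge0}$ be its valuation ring. As in \cite{GHHPS}, the $A$-side is the $\Z$-graded relative Fukaya category $\cF(X,D,\kappa;\Lambda)^\bc$ of Perutz and Sheridan \cite{PS}. Its objects are closed exact Lagrangian branes in $X\setminus D$ with bounding cochains.

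\subsection{Algebraic construction}\label{ss:B}
Let $\cT$ be a regular lattice triangulation of $\partial\Delta$, with vertex set $V_\cT\supset V$. Put $\Gamma=\Z^{V_\cT}$, with basis $e_\alpha$ and $\one=\sum e_\alpha$. Embed $M^*$ in $\Gamma$ by $u\mapsto(\langle u,\alpha\rangle)_\alpha$, and let $G$ be the diagonalizable group scheme with character group $\Pi=\Gamma/M^*$. Let $U_\cT\subset\mathbb A^{V_\cT}$ consist of the points whose vanishing coordinates span a simplex of $\cT$, or are absent. The smooth toric stack $\cY^*_\cT=[U_\cT/G]$ is a crepant resolution of the toric Fano variety $Y^*$ defined by the face fan of $\Delta$. For $b\in\Lambda^P$ set
\[W_b=-x^{\one}+\sum_{p\in P}b_p\,x^{\one+p},\qquad \cX^*_{\cT,b}=\{W_b=0\}\subset\cY^*_\cT .\]

\subsection{HMS: statement}\label{ss:statement}
Below, $R_0$ is the completed integral monoid ring of the Mori cone of $Y_\kappa$ (Section \ref{ss:ring}). It maps to $\Lambda_{\ge0}$ by $r^d\mapsto q^{\kappa(d)}$, and we write this map as $\phi\mapsto\phi(\kappa)$.

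\begin{main}\label{main}
Let $\Delta$ be any reflexive polytope of dimension $n\ge3$, and let $\kappa$ satisfy the MPCS condition. There are series $\phi_p\in R_0$ with constant terms $\pm1$ for which the following holds. For every field $\Bbbk$, every $K$ and every $\cT$, put $b_p=q^{\kappa_p}\phi_p(\kappa)$. Then:
\begin{enumerate}
\item $\cX^*_{\cT,b}$ is smooth over $\Lambda$;
\item there is a quasi-equivalence of $\Z$-graded $\Lambda$-linear $A_\infty$ categories
\[\Perf\cF(X,D,\kappa;\Lambda)^\bc\simeq D^b_{dg}Coh(\cX^*_{\cT,b}).\]
\end{enumerate}
\end{main}

For $n\le4$ every $\Delta$ admits a suitable $\kappa$. If in addition $\cT$ uses all boundary lattice points, then $\cX^*_{\cT,b}$ avoids the stacky locus and is Batyrev's crepant resolution \cite[\S\S2.2, 4.2]{Bat}. Hence:

\begin{maincor}
For every reflexive polytope of dimension three or four, HMS holds in every characteristic between the relative Fukaya category of $X$ and a smooth projective member of Batyrev's mirror family.
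\end{maincor}

\begin{rmk}
Conjecture A of \cite{GHHPS} concerns simplicial $\Delta$ and the hypersurface in $Y^*$ itself. If that hypersurface is singular, as for the mirror quintic, its derived category is not proper and so cannot be the Fukaya category. One must use the stack, for which $\cT$ is the face triangulation. With this reading, Theorem \ref{main} proves the conjecture for the relative Fukaya category whenever $X$ is smooth of dimension at least two, and extends it to non-simplicial $\Delta$. When $Y^*$ is smooth, the stack is the variety.
\end{rmk}

\begin{rmk}
We do not treat orbifold $X$, K\"ahler classes that do not come from $Y_\kappa$, or elliptic curves (for which see \cite{LP}). Nor do we identify the $\phi_p$ with the hypergeometric formula for the mirror map.
\end{rmk}

\begin{rmk}\label{rmk:inputs}
Besides the constructions of \cite{PS} and the skeleton of \cite{Zh}, we use two substantial earlier results, Theorems \ref{thm:GS} and \ref{thm:PSS}. Some of the references for the first are written over $\C$. Their validity over any field is recorded at the end of \cite[\S4.1]{GHHPS}, and we rely on it as that paper does; see also \cite{Sh22,Sh24}, which use integer coefficients. For HMS in characteristic zero only the statement over $\C$ is needed: replace $\Z$ by $\Q$ below, and $\pm1$ by $\Q^*$.
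\end{rmk}

\subsection{Overview of proof}\label{ss:overview}
We follow Seidel's strategy of deforming from $X\setminus D$. When $Y^*$ is singular, the mirror of $X\setminus D$ can have deformations that are not hypersurfaces in $\cY^*_\cT$. They correspond to the separate components of the $D_p$, and the versality argument of \cite{GHHPS} does not exclude them. We exclude them by monodromy.

Rotating the coefficients of $f$ gives autoequivalences of the relative Fukaya category (Section \ref{sec:setup}). Applied to the positive real locus, they produce spheres mirror to the line bundles on the toric boundary (Section \ref{sec:large}). We then lift the Cox coordinates $x_\alpha$ to morphisms between these spheres. Invariance under monodromy forces suitable lifts to commute and to satisfy one equation $W_b=0$ (Section \ref{sec:A}). These relations in degree zero already determine the $A_\infty$ category (Section \ref{sec:B}). Section \ref{sec:proof} proves smoothness by a tropical argument and split-generation by Nakayama's lemma.

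Several ideas come from earlier work. Rotation of coefficients is related to tensoring with line bundles in \cite{Han}. Shende \cite{Sh24} uses a sheaf-theoretic monodromy to represent line bundles by spheres. We need the monodromy of the algebraic family, since it must extend over $D$, and so we give a separate argument. Coordinate rings are built from a Lagrangian and a monodromy in \cite{Zas,BH}. Working over $\Z$, and excluding noncommutative deformations by showing that they are obstructed, are ideas from \cite{GHHPS2}. Our generation argument adapts the degree arguments of \cite{Sei,Orl}.

\section{Symplectic setup}\label{sec:setup}

\subsection{The coefficient ring}\label{ss:ring}
Let $\Nef\subset\R^P$ be the cone of effective nef toric divisors on $Y_\kappa$. It contains $\kappa$ in its interior. Let $\NE\subset\Z^P$ be the dual monoid, and put $\partial d=\sum d_p\,p\in M^*$. Let $R_u$ be the group of integral series in the monomials $r^d$ with $d\in \NE$ and $\partial d=u$. Put $R=\bigoplus_uR_u$, and let $\fm$ be the ideal of series without constant term. We say that $R_u$ has \emph{weight} $u$, and write $r_p$ for the monomial of the $p$th basis vector.

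Define $v(d)=\kappa(d)-\psi_\kappa(\partial d)$. For $\nu\ge0$ let $J_\nu$ be the closed span of the $r^d$ with $v(d)\ge\nu$. Let $J_\nu^+$ be the closed span of those with $v(d)>\nu$, or with $v(d)=\nu$ and $\partial d\notin\Delta^*$.

\begin{lem}\label{lem:ring}
We have $R_p=r_pR_0$ for $p\in P$. The groups $J_\nu$ and $J^+_\nu$ are ideals, and
\[\fa=J_\nu/J_\nu^+=\bigoplus_{u\in\Delta^*\cap M^*}\fa_u\]
is free abelian of finite rank. It has the following properties.
\begin{enumerate}
\item $\fm\,\fa_u=0$ for $u\ne0$, and $r_p\colon\fa_0\to\fa_p$ is bijective for $p\in P$.
\item If $\nu>0$ then $\fa^2=0$. If $\nu=0$ then $\fa=R/J_0^+$ has basis $1$, $r_p$ \textup($p\in P$\textup).
\end{enumerate}
\end{lem}
\begin{proof}
For $d\in\NE$, let $d^\circ\in\R^P_{\ge0}$ be the vector supported on the rays of a cone of $\Sigma_\kappa$ with $\partial d^\circ=\partial d$. Any nef divisor $a$ is linearly equivalent to an effective divisor $a'$ vanishing on those rays, and $a(d-d^\circ)=a'(d)\ge0$. So $d-d^\circ$ lies in the cone dual to $\Nef$. If $\partial d=p$ then $d^\circ$ is the $p$th basis vector, which proves $R_p=r_pR_0$. Moreover $v(d)=\kappa(d-d^\circ)\ge0$, with equality only if $d=d^\circ$.

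By strict convexity, $v(d+d')\ge v(d)+v(d')$, with equality only if $\partial d$ and $\partial d'$ lie in a common cone. On each cone the function $|u|=\max_\alpha(-\langle u,\alpha\rangle)$ is linear. It is a positive integer on non-zero lattice points, and $\Delta^*=\{|u|\le1\}$. Thus adding $d'\ne0$ to $d$ either increases $v$, or preserves $v$ and increases $|\partial d|$ by at least one. If $v(d)=0$ then $|\partial d|=\sum d_p$. All the claims follow; the rank is finite because $\kappa$ is interior to $\Nef$.
\end{proof}

\subsection{Relative Fukaya category}
The construction of \cite{PS} requires a cone $\tilde\Nef$ of effective semiample divisors supported on $D$. We take a cone generated by $\Nef$ and finitely many ample divisors, which contains a neighbourhood of $\kappa$. For each $p$, adding a linear function to $\psi_\kappa$ gives an ample divisor with support $\bigcup_{p'\ne p}D_{p'}$. We also ask that $\tilde\Nef$ contain a neighbourhood of this divisor in the effective cone.

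Weighting discs by their intersection numbers with the $D_p$ gives the \emph{ambient} relative Fukaya category $\cF_R$, a curved filtered $A_\infty$ category over $R$ (compare \cite{She20,GHHPS2}). By the last condition on $\tilde\Nef$, the discs weighted by $r_p$ are those in the class of a normal disc to a component of $D_p$. The morphism spaces of $\cF_R$ are free of finite rank. Modulo $\fm$ it is the exact category $\cF(X\setminus D;\Z)$, and the substitution $r^d\mapsto q^{\kappa(d)}$ gives $\cF(X,D,\kappa;\Lambda)$. An \emph{anchoring} of a Lagrangian is a lift to the universal cover of $M^*_{\C^*}$. Morphisms between anchored Lagrangians are graded by $M^*$, compatibly with the grading of $R$.

The auxiliary data in \cite{PS} are a Liouville domain $B\subset X\setminus D$ with a convex collar, and a system of divisors $\cV\subset X\setminus B$. Perturbation data consist of Hamiltonian terms supported in $B$, and almost complex structures which preserve the components of $\cV$ and lie in a fixed $C^0$-neighbourhood of the complex structure $J$ \cite[\S3.3]{PS}. Both are unperturbed on the collar. The category is independent of these choices up to curved filtered quasi-equivalence, and such equivalences induce quasi-equivalences on bounding cochains. Dependence on $J$ is not addressed in \cite{PS}, so we prove what we need.

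\begin{lem}\label{lem:inv}
A path of $\Delta$-regular polynomials induces a zigzag of graded $R$-linear curved filtered quasi-equivalences between the categories $\cF_R$ at its ends. Modulo $\fm$ this is symplectic parallel transport.
\end{lem}
\begin{proof}
Choose $\tilde\Nef$ to work along the whole path and to be invariant under permutations of the components of each $D_p$. By compactness it suffices to compare a fibre $X$ with a nearby fibre $X'$. We can choose $\cV$ to extend to nearby fibres, because the generators of $\tilde\Nef$ are ample or restricted from $Y_\kappa$. Fix two large nested sublevel sets $B^-\Subset B^+$ of the K\"ahler potential, disjoint from $\cV$.

By the arguments of Ehresmann and Moser, there is a diffeomorphism $X\to X'$ close to the identity which matches the systems of divisors and is exact symplectic near $B^+$. It preserves intersection numbers with the $D_p$. Use it to view the form $\omega'$, the complex structure $J'$ and the domain $B'^-$ of $X'$ as data on $X$. Let $J''$ be close to $J$, equal to $J'$ near $B'^-$, and equal to $J$ on the collar of $B^+$ and beyond it.

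For Lagrangians inside $B'^-$, choose regular perturbation data with Hamiltonian terms in $B'^-$, with almost complex structures very close to $J''$, and unperturbed on both collars. The second collar does not affect transversality, since none of the curves concerned is contained in the collars. These data are admissible both for $(B^+,\omega,J)$ and for $(B'^-,\omega',J')$: the Hamiltonian vector fields agree, and $C^0$-closeness is an open condition. So the two categories have a common full subcategory, defined by the same moduli spaces. The Liouville flow moves any closed exact Lagrangian inside $B'^-$, so both inclusions are curved filtered quasi-equivalences.
\end{proof}

The $\Delta$-regular polynomials form a connected space. We may therefore choose $f$ as we like.

\subsection{Lagrangian spheres}
\begin{lem}\label{lem:spheres}
Every graded anchored Lagrangian sphere $L\subset X\setminus D$ has a homogeneous, cohomologically unital bounding cochain. An isomorphism of such spheres in $\cF(X\setminus D;\Z)$ lifts to $\cF_R^\bc$, for any choice of bounding cochains.
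\end{lem}
\begin{proof}
Filtered homological perturbation gives a model $H^*(S^{n-1})\otimes R$ for the endomorphisms of $L$. This model has no elements of degree one. So $L$ has a bounding cochain modulo $\fm^N$ exactly when the curvature of the model vanishes modulo $\fm^N$. For $n\ge4$ the curvature vanishes for degree reasons.

For $n=3$ we argue as in \cite[\S8c]{Sei}. Choose a generic tame almost complex structure near $J$, preserving $\cV$ and equal to $J$ on the collar. The components of $\cV$ have positive genus by adjunction. Simple spheres, and simple discs with boundary on $L$, have expected dimensions $-2$ and $-1$. Hence there are no non-constant holomorphic spheres and, by \cite{Laz}, no non-constant discs. Given $N$, choose perturbation data very close to this structure, with very small Hamiltonian terms. By Gromov compactness $\mu^0_L=0$ modulo $\fm^N$. By independence of choices, the curvature of the model vanishes modulo every $\fm^N$.

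Since $HF^1(L,L)=0$, an isomorphism lifts to a cocycle, order by order. This cocycle acts invertibly on cohomology, by Nakayama's lemma. In particular the identity lifts to a class $e$ acting invertibly on both sides, and the solution $e'$ of $ee'=e$ is a unit.
\end{proof}

\section{Homological mirror symmetry at large radius}\label{sec:large}

Until Section \ref{sec:proof}, fix a regular triangulation $\cT$ with $V_\cT=V$. Write $\cY^*=\cY^*_\cT$, let $i\colon Z=\{x^\one=0\}\hookrightarrow\cY^*$ be its toric boundary, and let $Z_\tau$ be the closed stratum of a simplex $\tau$. For $F\in\Gamma$, let $\cO(F)$ be the associated torus-equivariant line bundle.

\subsection{Skeleta in families}
Choose positive heights $h(\alpha)$ inducing the cone over $\cT$. For $\theta\in\R^V$ put
\[f_\theta=-1+\sum_{\alpha\in V}e^{-2\pi i\theta_\alpha}\,t^{-h(\alpha)}z^\alpha .\]
For $t\gg0$ all $f_\theta$ are $\Delta$-regular, and we take $f=f_0$. Let $H_\theta$ be the tailored version of $\{f_\theta=0\}$, with the Liouville form of an adapted potential. Zhou \cite{Zh} shows that its Liouville vector field is gradient-like and Morse--Bott. It has one critical manifold for each simplex $\tau\in\cT$, a copy of
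\[\bT_\tau(\theta)=\{y\in M^*_\R/M^*:\langle y,\alpha\rangle\equiv\theta_\alpha \bmod \Z\text{ for all }\alpha\in\tau\},\]
and the skeleton is $\ff_\theta=\bigcup_\tau\tau\times\bT_\tau(\theta)$. Near each critical manifold, $H_\theta$ is a torus translate of $H:=H_0$.

The affine variety $\{f_\theta=0\}$ is Liouville homotopic to $H_\theta$, compatibly with gradings; see \cite[\S2.2, \S3.1, Appendix B]{GHHPS}, and \cite[\S5]{Ko} for non-unimodular triangulations. The homotopy interpolates linearly between potentials and between cutoff functions which do not depend on $\theta$. It is therefore a homotopy of families over $(\R/\Z)^V$, and it identifies the two monodromies. Write $\Phi_F$ for parallel transport from $\theta=0$ to $\theta=F\in\Gamma$, acting on graded anchored branes.

We use three kinds of Lagrangian in $H$.
\begin{itemize}
\item The positive real locus $L_0$ is a sphere on which the Liouville form vanishes. It is the part $\{y=0\}$ of $\ff_0$. Put $L_F=\Phi_FL_0$.
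\item For $\beta\in V$, the critical manifold $\bT_\beta=\bT_\beta(0)$ is an exact Lagrangian torus, meeting $L_0$ transversely in one point. We give it a translation-invariant spin structure.
\item For a maximal simplex $\sigma$, the points of $\bT_\sigma(0)$ are critical points of index $n-1$. Their lifts $y\in M^*_\R$ are indexed by $m=(\langle y,\alpha\rangle)_{\alpha\in\sigma}\in\Z^\sigma$. Let $C_{\sigma,m}$ be the corresponding anchored cocore. Among the cocores for $\sigma$, the sphere $L_0$ meets only $C_{\sigma,0}$, in one point of $M^*$-degree zero.
\end{itemize}

\begin{lem}\label{lem:transport}
In $\cW(H)$ we have $\Phi_FC_{\sigma,m}\cong C_{\sigma,m+F|_\sigma}$ as anchored objects up to shift, and $\Phi_F\bT_\beta\cong\bT_\beta$ as graded objects. For $u\in M^*$, the sphere $L_{F+u}$ is exact isotopic to $L_F$, with its anchoring translated by $u$.
\end{lem}
\begin{proof}
The critical manifolds move with $\theta$ by translations, which preserve gradings and spin structures. The ascending manifold of a top-index critical point meets the skeleton only at that point. So the cocores form smooth families of properly embedded cylindrical Lagrangians. Such families give isomorphic objects, and this proves the first two claims. For the last, $H_{\theta+su}$ is the translate of $H_\theta$ by $su$.
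\end{proof}

\subsection{Homological mirror symmetry for the affine hypersurface}
\begin{thm}[\cite{GS,Ku,GPS,Zh}]\label{thm:GS}
Let $k$ be an algebraically closed field. There are equivalences
\[\Psi\colon\Perf\cW(H;k)\simeq D^bCoh(Z),\qquad\Psi'\colon\Perf\cW(M^*_{\C^*},\ff_0;k)\simeq D^bCoh(\cY^*)\]
with $\Psi'\circ\cup\cong i_*\circ\Psi$, where $\cup$ is the cup functor. They have the following properties.
\begin{enumerate}[label=(\alph*)]
\item The cocores at the smooth points of $\ff_0$ over the open star of a vertex $\alpha$ split-generate the complexes supported on $Z_\alpha$.
\item $\Psi'$ is $M^*$-graded: it takes anchored objects to equivariant complexes, and the $M^*$-grading of morphisms to the grading by characters.
\item $\Psi'(\cup C_{\sigma,m})$ is a shift of $\cO(F)|_{Z_\sigma}$, for any $F$ with $F|_\sigma=m$.
\end{enumerate}
\end{thm}

The two equivalences and their compatibility are \cite[Theorem 7.4.1]{GS} combined with \cite[Theorems 1.1 and 1.4]{GPS}; see also \cite[\S4.2]{GHHPS}. We indicate how (a)--(c) are read off. Cocores corepresent microstalks, and in \cite{GS} restriction of microsheaves to the open star of $\tau$ corresponds to $!$-restriction to $Z_\tau$. This gives (a). The functor of \cite[\S5]{GPS} is determined by sending the conormals of the stars of a fine triangulation to their indicator sheaves, and continuation maps to inclusions. These data lift to the universal cover, where Kuwagaki's functor becomes the equivariant correspondence of \cite{FLTZ}. This gives (b). In the coordinates $\langle y,\alpha\rangle$, $\alpha\in\sigma$, the equivariant correspondence on the chart of $\sigma$ is a product of copies of the one for $[\mathbb A^1/\mathbb G_m]$. There the microstalk at $m\in\Z$ is corepresented by the fibre of $\cO(m)$ at the origin. This gives (c), after normalizing by a fixed line bundle. Signs are as in \cite{GHHPS}, so that $r_px^p$ has degree zero; the direction in which $\theta$ turns is immaterial.

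The functor $i_*$ is fully faithful on sheaves. So if two anchored objects correspond to sheaves on $Z$, these sheaves are equivariant, and $\Psi$ preserves the grading of the morphisms between them. Note also that a closed Lagrangian corresponds to a perfect complex, since its morphisms to every coherent complex are finite-dimensional.

\subsection{Spheres mirror to line bundles}
\begin{prop}\label{prop:lines}
After shifting $\Psi$, we have $\Psi(L_F)\cong\cO_Z(F)$ equivariantly for all $F\in\Gamma$. Moreover $\Psi(\bT_\beta)$ is a shifted skyscraper sheaf at a point of the open orbit of $Z_\beta$.
\end{prop}
\begin{proof}
By Lemma \ref{lem:transport} and (c), the perfect complex $\Psi(L_F)$ has a derived fibre of rank one at each fixed point $Z_\sigma$. So it is a shifted line bundle near these points. By (b) its cohomology sheaves are equivariant. The locus where it is not a shifted line bundle is therefore closed and invariant, and contains no fixed point, so it is empty.

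By (c) again, this line bundle has the same character as $\cO(F)$ at every fixed point. By the graded Nakayama lemma, the two are equivariantly isomorphic on each affine chart. Invariant functions on the charts and their overlaps are constant. The obstruction to gluing thus lies in $H^1(\cT;k^*)=H^1(S^{n-1};k^*)=0$.

The torus $\bT_\beta$ misses the cocores over the open star of each $\alpha\neq\beta$. By (a), the support of $\Psi(\bT_\beta)$ lies in the open orbit of $Z_\beta$, and is therefore finite. Since $HF^*(L_0,\bT_\beta)$ has rank one, $\Psi(\bT_\beta)$ is a shifted skyscraper. Finally $HF^*(L_F,\bT_\beta)\cong HF^*(L_0,\bT_\beta)$ as graded spaces, so the shift of $\Psi(L_F)$ does not depend on $F$.
\end{proof}

Choose one sphere $L_F$ for each class $F\in\Pi$, with a bounding cochain, and let $\cA\subset\cF_R^\bc$ be the full subcategory on these objects. Write $\cA_A$ for its base change to a ring $A$; the ideal $\fm$ acts as zero on $\Z$ and on the fields $k$. By Lemma \ref{lem:transport}, the $M^*$-gradings combine into a grading of $\hom(L_F,L_{F'})$ by the coset $F'-F\subset\Gamma$. In this grading the section $x^E$ has degree $E$, and $R_u$ has degree $-u$.

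By Lemmas \ref{lem:inv} and \ref{lem:spheres}, for each $\gamma\in V$ the monodromy gives a $\Gamma$-graded $R$-linear autoequivalence $\Phi_\gamma$ of $H^0\cA$ with $\Phi_\gamma L_F=L_{F+e_\gamma}$. It depends on a choice of isomorphisms between objects, which we are free to rescale. We will need no relations among the $\Phi_\gamma$.

\subsection{Cox coordinates}
\begin{lem}\label{lem:coh}
Over any field, $H^1(Z,\cO(e_\alpha))=0$. If $E$ is $0$, $e_\alpha$, $e_\alpha+e_\beta$ \textup(with $\alpha\neq\beta$\textup) or $\one$, then $H^0(Z,\cO(E))$ has as a basis the monomials $x^{E+u}$, $u\in M^*$, not divisible by $x^\one$.
\end{lem}
\begin{proof}
Use the sequence $0\to\cO(E-\one)\to\cO(E)\to\cO_Z(E)\to0$ and Serre duality, $H^j(\cO(E-\one))=H^{n-j}(\cO(-E))^\vee$. Complete toric strata have no higher cohomology. So $\cO(-e_\alpha)$ is acyclic, and $\cO$ and $\cO(-e_\alpha-e_\beta)$ have no cohomology in degrees above one. As $n\ge3$, it remains to prove $H^1(\cY^*,\cO(e_\alpha))=0$.

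The weight $u$ part of this group is $\tilde H^0$ of the subcomplex of $\cT$ spanned by the vertices $\gamma$ with $\langle u,\gamma\rangle<0$, omitting $\alpha$ if $\langle u,\alpha\rangle=-1$ \cite[\S9.1]{CLS}. All edges of $\Delta$ belong to $\cT$. From any of these vertices, an edge path on which $u$ decreases leads to the face where $u$ is minimal, and it avoids the omitted vertex. The graph of that face stays connected, or becomes empty, when one vertex is deleted. So $\tilde H^0=0$.
\end{proof}

Let $Q=\R^V/M^*$, with its cubical decomposition. Its vertices are the $F\in\Pi$ and its edges are the pairs $(F,\alpha)$. It is homotopy equivalent to a torus, so $H^j(Q;A)=\Hom(\wedge^jM^*,A)$ for any abelian group $A$.

\begin{lem}\label{lem:cox}
There are commuting elements $\bar x^F_\alpha\in H^0\cA_\Z(L_F,L_{F+e_\alpha})$ of degree $e_\alpha$, which over each algebraically closed field become the coordinates $x_\alpha$, after composing $\Psi$ with a torus translation. Each $\Phi_\gamma$ multiplies them by signs forming a $1$-cocycle on $Q$. Its class $s_\gamma\in\Hom(M^*,\pm1)$ is trivial on $\beta^\perp$ for every $\beta\in V$.
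\end{lem}
\begin{proof}
Over every field, the degree $e_\alpha$ part of $\hom(L_F,L_{F+e_\alpha})$ has one-dimensional $H^0$, and no $H^1$ or negative cohomology. So over $\Z$ its $H^0$ has a generator, which is non-zero over every field. The product of two such generators with $\alpha\neq\beta$ is non-zero over every field, so it generates its graded piece. The generators therefore commute up to signs. These signs form a $2$-cocycle, since $|V|\geq4$ and so products of three distinct coordinates are non-zero. Its class dies in $H^2(Q;\C^*)$, so it is zero, and we can adjust the signs. Over $k$, the resulting elements differ from the $x_\alpha$ by a $1$-cocycle, and $H^1(Q;k^*)$ is the torus.

Clearly $\Phi_\gamma$ acts by a cocycle of signs. Let $u\in\beta^\perp$, and choose $E\ge0$ with $E_\beta=0$ and $E+u\ge0$. Over $\C$, the monomials $x^{E+u}$ and $x^E$ induce isomorphisms between the same pair of lines $HF^*(-,\bT_\beta)$. Their ratio is the value of the character $u$ at the point $\Psi(\bT_\beta)$, whatever the starting object. Since $\Phi_\gamma$ fixes $\bT_\beta$, it preserves this ratio. It also multiplies the ratio by $s_\gamma(u)$, so $s_\gamma(u)=1$.
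\end{proof}

\section{Deforming the \texorpdfstring{$B$}{B}-side}\label{sec:B}

The next result shows that relations in $H^0$ determine the whole category.

\begin{prop}\label{prop:functor}
Let $A$ be $\Lambda_{\ge0}$ or $k[\varepsilon]/\varepsilon^2$, with a homomorphism $R\to A$ taking $\fm$ into the maximal ideal $\fm_A$. Suppose that the $\bar x_\alpha^F$ have lifts in $H^0\cA_A$ which commute and satisfy $W_b=0$, where $b\in\fm_A^P$ does not depend on $F$. Let $\cX_A\subset\cY^*_A$ be defined by $W_b$. Then there is an equivalence $\Perf(\cX_A)\simeq\Perf(\cA_A)$ sending $\cO(F)$ to $L_F$.
\end{prop}
\begin{proof}
Let $k$ be the residue field. A perfect complex over $A$ is equivalent to a minimal one. So if its reduction has no cohomology in some degree, neither does it. This may be tested over $\bar k$.

Let $S=A[x_\alpha]/(W_b)$. It is graded by $\Pi$, with pieces that are free of finite rank over $A$. View it as a category $\mathcal S$ with set of objects $\Pi$. The lifts define a functor $\mathcal S\to H^0\cA_A$. By Proposition \ref{prop:lines}, $\cA_A$ has no negative cohomology. Hence, in a dg model,
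\[H^0\cA_A\xleftarrow{\ \sim\ }\tau_{\le0}\cA_A\longrightarrow\cA_A,\]
and the functor lifts to $\cA_A$, uniquely up to isomorphism. This gives
\[\Theta\colon\Perf([\Spec S/G])=\Perf(\mathcal S)\to\Perf(\cA_A).\]
By the same uniqueness and Lemma \ref{lem:cox}, $\Theta\otimes\bar k$ is restriction to $Z$ followed by $\Psi^{-1}$.

By the Thomason--Neeman localization theorem, $\Perf(\cX_A)$ is the idempotent completion of the quotient of $\Perf(\mathcal S)$ by the twists of the Koszul complex on generators of the irrelevant ideal. The image under $\Theta$ of such a complex has a perfect endomorphism complex whose reduction is acyclic. So the image is zero, and $\Theta$ descends to $\Perf(\cX_A)$.

The complex $R\Gamma(\cX_A,\cO(E))$ is the cone of $W_b\colon R\Gamma(\cY^*_A,\cO(E-\one))\to R\Gamma(\cY^*_A,\cO(E))$. It is perfect and compatible with base change. So between line bundles, $\Theta$ is a map of perfect complexes whose reduction is a quasi-isomorphism, and hence is a quasi-isomorphism itself. The $\cO(F)$ and the $L_F$ split-generate the two sides.
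\end{proof}

\section{Deforming the \texorpdfstring{$A$}{A}-side}\label{sec:A}

\subsection{First-order deformation classes}
By Lemma \ref{lem:ring}, for each $p\in P$ there is a homomorphism $R\to k[\varepsilon]/\varepsilon^2$ sending $r_p$ to $\varepsilon$ and all other non-constant monomials to zero. Let $a_p\in HH^2(\cA_k)$ be the class of the resulting deformation.

\begin{thm}[{\cite[Propositions 6.6 and 6.11]{GHHPS}, using \cite{GP20,GP21}}]\label{thm:PSS}
For every field $k$, the class $a_p$ is the image under the closed--open map of a non-zero class in $SH^2(X\setminus D;k)$.
\end{thm}

These propositions are stated under the standing hypotheses of \cite{GHHPS}, so we explain why those hypotheses are not needed. Let $SD_p$ be the normal circle bundle of the open stratum of $D_p$. The class in question is the log PSS image of $1\in H^0(SD_p)$. The proofs use three facts.
\begin{itemize}
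\item There is an ample divisor with support $\bigcup_{p'\ne p}D_{p'}$. This excludes sphere bubbling, both for the log PSS map and for discs meeting only $D_p$ \cite[Lemma 6.3, Corollary 6.4]{GHHPS}.
\item Since $\Sigma_\kappa$ is simplicial, the only orbits in the class $p\in M^*$ wind once around $D_p$. They all have the same action. So in this class the spectral sequence of \cite{GP20} degenerates, and the log PSS map is an isomorphism from $H^{*-2}(SD_p)$.
\item The Lagrangians are simply connected, hence exact for every primitive of the K\"ahler form. This is used in the maximum principle.
\end{itemize}
All three hold here, and none involves $Y^*$ or the characteristic. Connectedness of $D_p$ serves only to make $H^0(SD_p)$ one-dimensional, which we do not use. For the identification of $a_p$ with the disc count used there, see \cite[\S9.4]{PS} and \cite[\S\S4.4, 5]{She20}.

\begin{cor}\label{cor:nonzero}
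The class $a_p$ is non-zero over every algebraically closed field.
\end{cor}
\begin{proof}
Since $H$ is Weinstein, $SH^*(H)\to HH^*(\cW(H))$ is an isomorphism \cite{Gan,CDGG}. By Proposition \ref{prop:lines}, the derived category of $\cA_k$-modules is $D_{qc}(Z)$, and $\Perf\cW(H)=D^bCoh(Z)$ embeds in it fully faithfully. So the restriction $HH^*(\cW(H))\to HH^*(\cA_k)$ is an isomorphism, by the theorem of Keller and Lowen--Van den Bergh on restriction along such embeddings \cite[\S4]{LV}.
\end{proof}

\subsection{Structure constants}
Let $C$ be a bounded complex of graded free $R$-modules of finite rank. Suppose $H^j(C\otimes k)=0$ for all fields $k$. Then $H^j(C\otimes I/I')=0$ for all monomial ideals $I'\subset I$, by universal coefficients and successive approximation. Together with Lemma \ref{lem:coh}, this shows that each $\bar x^F_\alpha$ has a homogeneous lift $x_\alpha^F\in H^0\cA$.

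Order $V$, and write $x^E$ for the ordered composite starting at a given object. Apply the same observation to the cone of the map defined by these composites. It shows that the $x^E$ not divisible by $x^\one$ are linearly independent over every monomial quotient of $R$. It also shows that they form a basis in the degrees listed in Lemma \ref{lem:coh}. Thus, starting at $L_F$, we have unique expansions
\begin{align}
x_\gamma x_\alpha-x_\alpha x_\gamma&=\sum_u\lambda_{\gamma\alpha,u}(F)\,x^{e_\gamma+e_\alpha+u},\label{eq:comm}\\
x^\one&=\sum_{u\in\partial\Delta^*}b_u(F)\,x^{\one+u},\label{eq:rel}\\
\Phi_\gamma(x_\alpha^F)&=\sum_ug_{\gamma\alpha,u}(F)\,x^{e_\alpha+u},\label{eq:mon}
\end{align}
with coefficients in $R_u$. The monomials in \eqref{eq:mon} start at $L_{F+e_\gamma}$. Exponents must be non-negative, so every weight that occurs lies in $\Delta^*$. A weight $u\ne0$ occurs in \eqref{eq:comm} only if $V(u)\subset\{\alpha,\gamma\}$, and in \eqref{eq:mon} only if $V(u)=\{\alpha\}$.

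\begin{lem}\label{lem:compare}
Work modulo $J_\nu^+$, possibly after tensoring with $\Q$. Suppose that $\lambda_{\gamma\alpha,u}(F)$ and $b_u(F)-b_u(F')$ lie in $\fa_u$ for all $u\ne0$. Suppose also that $\lambda_{\gamma\alpha,0}(F)=\omega(e_\gamma,e_\alpha)$ for an alternating form $\omega$ on $\Gamma$ with values in $\fa_0$, which is zero if $\nu=0$. Then whenever $V(u)\ne\{\gamma\}$,
\begin{equation}\label{eq:key}
b_u(F+e_\gamma)-b_u(F)=\omega(e_\gamma,u)\,b_u(F)-\sum_{\alpha\ne\gamma}\lambda_{\gamma\alpha,u}(F+e_{>\alpha}),
\end{equation}
where $e_{>\alpha}=\sum_{\beta>\alpha}e_\beta$. The sum has at most one term, and has none if $u$ is a vertex of $\Delta^*$.
\end{lem}
\begin{proof}
Let $W_F=0$ be the relation \eqref{eq:rel}, with all terms on the left. Expand the identity
\[x_\gamma W_F-\bigl(1+\omega(e_\gamma,\one)\bigr)W_{F+e_\gamma}x_\gamma=0 .\]
Moving $x_\gamma$ through $x^E$ produces a factor $1+\omega(e_\gamma,E)$, together with terms involving the $\lambda_{\gamma\alpha,u}$ for $u\ne0$. The latter are killed by $\fm$, so they survive only for $E=\one$. The result is a sum of monomials of degree $\one+e_\gamma+u$, whose coefficients are the differences between the two sides of \eqref{eq:key}. These coefficients are killed by $\fm$, so only the reductions of the monomials matter. The reductions with $V(u)=\{\gamma\}$ vanish, and the others are independent. Finally, a term of the sum requires $\alpha\in V(u)\subset\{\alpha,\gamma\}$.
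\end{proof}

For $u$ with $|V(u)|=2$, equation \eqref{eq:key} allows $b_u(F)$ to vary with $F$, at the price of a non-zero commutator. These are the extra deformations mentioned in Section \ref{ss:overview}.

\subsection{The deformed Cox ring}
\begin{thm}\label{thm:relations}
The lifts $x_\alpha^F$ can be chosen to commute and to satisfy $W_b=0$, where $b_p=r_p\phi_p$ does not depend on $F$ and $\phi_p\in R_0$ has constant term $\pm1$.
\end{thm}
\begin{proof}
Let $\nu$ run through the discrete set of values of $v$ on $\{d\in\NE:\partial d\in\Delta^*\}$. We show by induction that the lifts and the functors $\Phi_\gamma$ can be adjusted so that, modulo $J_\nu^+$:
\begin{enumerate}[label=(\Roman*)]
\item all $\lambda_{\gamma\alpha,u}(F)$ vanish;
\item $b_u(F)$ does not depend on $F$, and vanishes if $u$ is a root;
\item $\Phi_\gamma(x_\alpha^F)=x_\alpha^{F+e_\gamma}$.
\end{enumerate}
The adjustments at stage $\nu$ lie in $J_\nu$, so they converge. All computations at stage $\nu$ are modulo $J_\nu^+$.

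\smallskip\noindent\emph{The case $\nu=0$.}
All coefficients whose weight is a root vanish by Lemma \ref{lem:ring}, and $\lambda_{\gamma\alpha,0}=0$ by Lemma \ref{lem:cox}. Write $b_p(F)=c_p(F)r_p$ with $c_p(F)\in\Z$.

We claim that $c_p$ is not identically zero modulo any prime $\ell$. Otherwise, change base along the homomorphism $R\to\overline{\mathbb F}_\ell[\varepsilon]/\varepsilon^2$ associated to $p$. By \eqref{eq:key} the lifts commute, and they satisfy $x^\one=0$. Proposition \ref{prop:functor} then shows that the deformation is trivial, contradicting Corollary \ref{cor:nonzero}.

Applying $\Phi_\gamma$ to \eqref{eq:rel} gives
\[c_p(F+e_\gamma)=s_\gamma(p)\,c_p(F).\]
If $p$ is a vertex, then $c_p$ is constant by \eqref{eq:key} and non-zero by the claim, so $s_\gamma(p)=1$. For $\beta\in V(p)$ we have $M^*=\Z p\oplus\beta^\perp$. So $s_\gamma=1$ by Lemma \ref{lem:cox}. We can now arrange (III) by changing the signs of the isomorphisms $\Phi_\gamma L_F\cong L_{F+e_\gamma}$. Every $c_p$ is constant, hence equal to $\pm1$ by the claim. This gives (II), and (I) follows from \eqref{eq:key}.

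\smallskip\noindent\emph{The case $\nu>0$.}
By induction, (I)--(III) hold up to errors in $\fa$. We remove the errors in four steps.

\emph{Step 1: commutators of weight zero.} Reordering a product of three distinct generators shows that $\lambda_{\gamma\alpha,0}(F)$ is a $2$-cocycle on $Q$ with values in $\fa_0$. Rescaling the generators by elements of $1+\fa_0$ changes it by an arbitrary coboundary. We show that its class in $\Hom(\wedge^2M^*,\fa_0)$ vanishes. Since $\fa_0$ is torsion-free, we may check this over $\Q$. There the class extends to an alternating form $\omega$ on $\Gamma$, and after rescaling we may assume that the cocycle equals $\omega$. For a vertex $p$, equation \eqref{eq:key} reads
\[b_p(F+e_\gamma)-b_p(F)=c_p\,r_p\,\omega(e_\gamma,p).\]
Sum this around a loop in $Q$ representing $w\in M^*$. By Lemma \ref{lem:ring} we get $\omega(w,p)=0$. The vertices span $M^*_\Q$, so the class vanishes. Rescale over $\Z$ so that $\lambda_{\gamma\alpha,0}=0$.

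\emph{Step 2: roots.} Let $V(u)=\{\alpha\}$. Add an element of $\fa_u\,x^{e_\alpha+u}$ to $x_\alpha^{F+e_{>\alpha}}$. This changes $b_u(F)$ by an arbitrary element of $\fa_u$, and changes no other coefficient of \eqref{eq:rel}. So we can make $b_u(F)=0$ for all roots $u$ and all $F$. Then \eqref{eq:key} gives $\lambda_{\gamma\alpha,u}=0$ for all roots $u$. It also shows that $b_p(F)$ is constant for every vertex $p$.

\emph{Step 3: monodromy.} Fix $\gamma$, and write $g_{\gamma\alpha,0}(F)=1+\sigma_\alpha(F)$ with $\sigma_\alpha(F)\in\fa_0$. Applying $\Phi_\gamma$ to \eqref{eq:comm} shows that $\sigma$ is a $1$-cocycle on $Q$. Let $[\sigma]\in\Hom(M^*,\fa_0)$ be its class. Now apply $\Phi_\gamma$ to \eqref{eq:rel}, and compare with the same relation at $F+e_\gamma$. The coefficients of the roots give $g_{\gamma\alpha,u}=0$ for $u\ne0$. The edge paths underlying $x^{\one+p}$ and $x^\one$ differ by the loop $p$, so the other coefficients give
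\begin{equation}\label{eq:sigma}
b_p(F+e_\gamma)=\bigl(1+[\sigma](p)\bigr)\,b_p(F).
\end{equation}
By Step 2, $[\sigma]$ vanishes on the vertices, and so $[\sigma]=0$. Rescaling the isomorphisms $\Phi_\gamma L_F\cong L_{F+e_\gamma}$ gives (III).

\emph{Step 4.} Equation \eqref{eq:sigma} now gives (II) for every $p\in P$. Then \eqref{eq:key} shows that the remaining commutators, those with $|V(u)|=2$, vanish. This gives (I).

In the limit $b_p\in R_p=r_pR_0$, and the constant term of $b_p/r_p$ is $c_p=\pm1$.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

\subsection{Specialization to the Novikov field}
Put $b_p=q^{\kappa_p}\phi_p(\kappa)$. Then $\val(b_p)=\kappa_p$ in every characteristic. Apply Theorem \ref{thm:relations} and Proposition \ref{prop:functor} with $A=\Lambda_{\ge0}$, and then tensor with $\Lambda$. For our triangulation with $V_\cT=V$ we obtain
\begin{equation}\label{eq:embed}
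\Perf(\cX^*_{\cT,b})\simeq\Perf(\cA_\Lambda)\subset\Perf\cF(X,D,\kappa;\Lambda)^\bc .
\end{equation}

\subsection{Smoothness of the mirror}
\begin{prop}\label{prop:smooth}
If $\val(b_p)=\kappa_p$ for all $p$, then $\cX^*_{\cT,b}$ is smooth, for every $\cT$ and in every characteristic.
\end{prop}
\begin{proof}
The group $G$ need not be smooth, so we use the presentation
\[\cY^*_\cT=[(U_\cT\times\Spec\Lambda[M^*])/\mathbb G_m^{V_\cT}].\]
The equation becomes $\sum_{p\in P\cup\{0\}}m_p=0$, where $m_p=b_px^{\one+p}\chi^p$, $b_0=-1$ and $\kappa_0=0$. Suppose it has a singular point over $\overline\Lambda$. Differentiating along the torus factor gives
\begin{equation}\label{eq:sing}
\sum_pm_p\cdot(1,p)=0\quad\text{in }(\Z\oplus M^*)\otimes\overline\Lambda .
\end{equation}

Let $\tau$ be the set of vanishing coordinates. Define $m_p'$ like $m_p$, but with these coordinates replaced by $1$. Up to a common constant, $\val(m'_p)=\kappa_p+\langle p,w\rangle$ for some $w\in M_\R$. We have $m_p=m'_p$ on the face of $\Delta^*$ where $\langle\,\cdot\,,\alpha\rangle=-1$ for all $\alpha\in\tau$, and $m_p=0$ elsewhere. The points of $P\cup\{0\}$ on this face where $\val(m_p')$ is minimal are the vertices of a simplex $\rho$ in the triangulation of $\Delta^*$ given by $\Sigma_\kappa$. The leading terms of \eqref{eq:sing} give a linear relation among the vectors $(1,p)$, $p\in\rho$, over the residue field, with all coefficients non-zero.

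If $0\in\rho$, choose $\alpha\in V$ whose facet contains the other vertices of $\rho$. Pairing the relation with $(1,\alpha)$ gives a contradiction. If $\rho$ lies in a face of codimension at least two, its vertices are part of a basis of $M^*$ by the MPCS condition, which is again a contradiction.

So $\rho$ meets the interior of the facet dual to some $\alpha\in V$, and $\tau\subset\{\alpha\}$. Let $-\mu$ be the value of $\kappa_p+\langle p,w\rangle$ on $\rho$. The convex function $\psi_\kappa+w-\mu\alpha$ is non-negative on the cone over this facet, and vanishes at an interior point of that cone. Hence it is non-negative everywhere. Its zero set is a cone of $\Sigma_\kappa$ containing $\rho$, so it lies in the cone over the facet. Therefore
\[\kappa_p+\langle p,w\rangle>\mu\langle p,\alpha\rangle\qquad\text{for all }p\in P\text{ with }\langle p,\alpha\rangle\ge0 .\]
If $\tau=\emptyset$ then $\mu>0$, since $0\notin\rho$. In that case $m_0$ is the unique term of least valuation in $\sum(1+\langle p,\alpha\rangle)m_p$, contradicting \eqref{eq:sing}. If $\tau=\{\alpha\}$, the derivative of the equation in $x_\alpha$ is $\sum_{\langle p,\alpha\rangle=0}m_p'$. Here $m'_0$ is the unique term of least valuation, so the derivative is non-zero.
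\end{proof}

\subsection{Changing the triangulation}
The following is the window argument of \cite{HW,HL,BFK}. We include it to cover every characteristic.

\begin{prop}\label{prop:windows}
Up to quasi-equivalence, $\Perf(\cX^*_{\cT,b})$ does not depend on $\cT$.
\end{prop}
\begin{proof}
Use one variable for each lattice point of $\partial\Delta$, and enlarge $G$ accordingly. The stacks $\cY^*_\cT$ are the GIT quotients for the chambers whose closures contain the class $\one$ \cite[Chapters 14--15]{CLS}. So it suffices to cross a wall containing $\one$.

Let $\ell=(\ell_\alpha)$ be a cocharacter orthogonal to the wall. Then $\sum\ell_\alpha=0$; put $\eta=\sum_{\ell_\alpha>0}\ell_\alpha$. Let $U_0$ be the semistable locus of a generic point of the wall. The adjacent semistable loci are $U_0\setminus S_\pm$, where $S_\pm$ is defined by the variables with $\pm\ell_\alpha>0$. The set $S_\pm\cap U_0$ is covered by charts on which only variables of weight zero are inverted. So all $\ell$-weights of the local cohomology of $\cO_{U_0}$ along $S_\pm$ have absolute value at least $\eta$. The same holds for $\cO_{U_0}/(W_b)$, since $W_b$ has weight zero.

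Consider the thick subcategory on $[(U_0\cap\{W_b=0\})/G]$ generated by the $\cO(E)$ with $0\le\ell(E)<\eta$. By the bound on weights, it restricts fully faithfully to both sides of the wall. The Koszul complexes of the equations of $S_\pm$ show that its image contains every $\cO(E)$. So both restrictions are equivalences.
\end{proof}

\subsection{Split-generation}
\begin{prop}\label{prop:generate}
The spheres $L_F$ split-generate $\cF(X,D,\kappa;\Lambda)^\bc$.
\end{prop}
\begin{proof}
Let $L$ be any object. Its bounding cochain has positive valuation. So $L$ is defined over $\Lambda_{\ge0}$, where it is unital by the last argument in Lemma \ref{lem:spheres}, and it reduces to a closed exact brane $\bar L$. Over $\overline\Bbbk$, the complex $\Psi(\bar L)$ is perfect. For a finite sum $\mathcal G$ of the $L_F$, define the twist
\[T_{\mathcal G}(C)=\Cone\bigl(\hom(\mathcal G,C)\otimes\mathcal G\to C\bigr).\]
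Morphism complexes over $\Lambda_{\ge0}$ are perfect, and twists commute with base change.

Suppose $C\in D^bCoh(Z)$ has cohomology in degrees at most $c$. Take finitely many $\cO(F)$ representing all characters of all stabilizers, and twist them by a very negative power of an ample line bundle from the coarse moduli space. Let $\mathcal G$ be their sum. By Serre's theorems, the cohomology sheaves of $C$ are generated by $\mathcal G$ and have no higher $\mathrm{Ext}$ from $\mathcal G$. So $T_{\mathcal G}(C)$ has cohomology in degrees at most $c-1$.

Iterating, we find $\mathcal G_1,\dots,\mathcal G_m$ such that $T_{\mathcal G_m}\cdots T_{\mathcal G_1}\Psi(\bar L)$ lies in arbitrarily negative degrees. Since $\Psi(\bar L)$ is perfect and $Z$ has finite cohomological dimension, for large $m$ there are no non-zero morphisms of degree zero from $\Psi(\bar L)$ to this complex.

Now form $C=T_{\mathcal G_m}\cdots T_{\mathcal G_1}L$ over $\Lambda_{\ge0}$. It fits into an exact triangle $C'\to L\to C$ with $C'\in\Perf(\cA_{\Lambda_{\ge0}})$. The reduction of the perfect complex $\hom(L,C)$ has no $H^0$, so $H^0\hom(L,C)=0$ by Nakayama's lemma. The triangle splits, and $L$ is a summand of $C'$. This remains true over $\Lambda$.
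\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take the series $\phi_p$ from Theorem \ref{thm:relations}. Part (1) is Proposition \ref{prop:smooth}. The inclusion in \eqref{eq:embed} is an equivalence by Proposition \ref{prop:generate}. By Proposition \ref{prop:windows}, we may replace $\cT$ by any regular triangulation. Finally $\Perf(\cX^*_{\cT,b})=D^b_{dg}Coh(\cX^*_{\cT,b})$ by part (1), and this proves part (2).
\end{proof}

\end{document}
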